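# The Exact Space-Pass Exponent of Gap Cycle Counting

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the **space-pass tradeoff** of gap cycle counting. For all constants $k$ and $p$ with $k\ge 4p$, distinguishing a disjoint union of $k$-cycles from a disjoint union of $2k$-cycles, or from a Hamiltonian cycle, in $p$ passes takes
$$n^{1-1/\lfloor k/2p\rfloor}$$
space, up to a factor $O(\log n)$. For $k<4p$, logarithmic space suffices. For two-party protocols with $r$ messages, the exponent is $1-1/\lceil k/2r\rceil$. This settles the tradeoff asked for by Verbin and Yu (SODA 2011) and by Assadi, Kol, Saxena, and Yu (FOCS 2020).

The previous lower bound for this problem was $n^{1-O(k^{-1/2p})}$. Assadi and N (STOC 2021) proved $n^{1-O(p/k)}$ for a variant whose inputs also contain "noise" paths. We remove the noise and find the exact exponent of both variants. The proof is an induction on messages that passes to a **double cover** of the graph in order to lengthen its cycles unnoticed.

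## 1 Introduction

How much memory does it take to tell, in a few passes over the edges, whether a graph is made of short cycles or long ones? This question underlies many streaming lower bounds for estimating graph parameters and testing graph properties.

There is a natural algorithm: sample some edges, grow a path from each of them in every pass, and hope that the paths join up into a cycle. We show that, for constant cycle length, this algorithm is optimal up to a logarithmic factor.

### 1.1 Gap Cycle Counting Without Noise

In *gap cycle counting*, an $n$-vertex graph is promised to be a disjoint union of $k$-cycles or of $2k$-cycles. Verbin and Yu [VY11] proved that one pass requires $n^{1-O(1/k)}$ space and asked what happens with more rounds. Assadi, Kol, Saxena, and Yu [AKSY20] proved a $p$-pass bound of $n^{1-O(k^{-1/2p})}$, also for $k$-cycles versus a Hamiltonian cycle, and left the right tradeoff open.

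Assadi and N [AN21] obtained $n^{1-O(p/k)}$ for a *noisy* variant, in which two thirds of the vertices lie on paths with $k-1$ edges. Their proof gives the exponent $1-112(p+2)/(k-4)$, and they describe an algorithm with exponent $1-1/\lceil k/2p\rceil$. As they note, later XOR lemmas [Yu22, IR24] extend their bound to two-party protocols. The noisy variant has also been studied in random-order streams [AS23]. To our knowledge, the noiseless bound of [AKSY20] has not been improved.

> **Result 1.** Fix $k\ge3$ and $p\ge1$, and let $t=\max\{1,\lfloor k/2p\rfloor\}$. The $p$-pass space complexity of each of the following problems is $\Omega(n^{1-1/t})$ and $O(n^{1-1/t}\log n)$:
> - $k$-cycles versus $2k$-cycles;
> - $k$-cycles versus a Hamiltonian cycle;
> - noisy gap cycle counting.
>
> For even $k$, the first two problems have $r$-message two-party communication complexity within the same bounds, with $t=\lceil k/2r\rceil$.

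Thus logarithmic space suffices when $p>k/4$, and $\Omega(\sqrt n)$ space is needed otherwise. Because of the rounding, the upper bound also improves that of [AN21].

The constants in Result 1 depend on $k$, and we do not determine the exact tradeoff when $k$ grows with $n$. For that range, Appendix B removes the noise from the bound of [AN21] by a separate reduction.

### 1.2 Graph Streaming Lower Bounds from Gap Cycle Counting

> **Result 2.** Fix $\varepsilon>0$ and $p$, and let $k<1/\varepsilon$ be an odd integer with $k\ge4p$. The following problems need $\Omega(n^{1-1/\lfloor k/2p\rfloor})$ space in $p$ passes, even on planar graphs:
> - $\varepsilon$-testing connectivity, cycle-freeness, or bipartiteness;
> - $(1+\varepsilon)$-approximating matching size, maximum cut value, or minimum spanning tree weight.

This replaces the exponent $1-O(\varepsilon p)$ of [AN21] by $1-(2+o(1))\varepsilon p$ as $\varepsilon p\to0$. For maximum cut and bipartiteness on general graphs, Fei, Minzer, and Wang [FMW26] prove the stronger bound $n\cdot2^{-O(p)}$. For those two problems, our contribution is the bound on 2-regular graphs.

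### 1.3 Hiding Cycles by Double Covers

Without noise, the inputs of the players are correlated, since every path must close up. The noise in [AN21] is what allows a reduction to independent inputs. We instead alternate between two statements.

1. If the players cannot *find* a short cycle with $T$ messages, then they cannot *detect* with $T$ messages that the cycles were lengthened. This holds even if they are told afterwards which edges belong together.
2. If they cannot detect lengthening with $T-1$ messages, then they cannot find a short cycle with the $T$-th. Otherwise they would also find many edges on one long cycle. A long cycle can be built from a path and its mirror image, and paths have independent edges.

The first statement uses the Fourier method for hidden parities of [GKKRW07, VY11]. Mirror images of a layered graph also appear in the construction of [AN21]. To analyze paths we use the structure-versus-pseudorandomness decomposition of [GPW17], which was applied to pointer chasing in [MYZ25] and to random matchings in [FMW25, FMW26]. Our two-party game is a bounded-round version of the interleaved product problem of Gowers and Viola [GV19].

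## 2 Notation and Preliminaries

Logarithms are in base 2. Outside Appendix B, hidden constants may depend on $k$, $p$, and $r$. Algorithms are randomized and must succeed with probability $2/3$ for every edge order. In an $r$-message protocol, the receiver of the last message gives the answer.

**Layered graphs.** A *layered graph of width $m$* has vertex sets $V_i$ for $i\in\mathbb Z_k$, each a copy of $[m]$. Its *layers* are bijections $\pi_i:V_i\to V_{i+1}$, viewed as perfect matchings. We name an edge by its tail.

The *product* of the graph is $\pi_{k-1}\cdots\pi_0\in S_m$. A $j$-cycle of the product is a $jk$-cycle of the graph. The *origin* of $v\in V_i$, for $0\le i<k$, is the vertex of $V_0$ that is $i$ steps behind it. Let $\mathcal D_g$ be the uniform distribution on layered graphs with product $g$. We use two operations.

- **(L1)** Relabeling $V_1,\dots,V_{k-1}$ uniformly at random turns any graph with product $g$ into a sample of $\mathcal D_g$.
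- **(L2)** Replacing $\pi_{k-1}$ by $g'\pi_{k-1}$ turns $\mathcal D_g$ into $\mathcal D_{g'g}$ and preserves origins.

**Games.** A *game* consists of an even $k\ge4$, an owner $o(i)$ for each layer, and a speaking order $q_1,\dots,q_R$. Two of the owners are designated Alice and Bob. Each player sees the layers he owns and writes on a blackboard. An *$s$-bit protocol* has messages of fixed lengths with total at most $s$. At the end, a referee sees the transcript and every input except Alice's.

Extend $o$ periodically to $\mathbb Z$. Layer $i$ *reaches* layer $j$ if the owners of the consecutive layers from $i$ to $j$, in that order and including both ends, form a subsequence of $q_1,\dots,q_R$.

**Definition 2.1.** A game is *$t$-hard* if:

- **(G1)** Adjacent layers have different owners, and $o(-i)=o(i)$ for all $i$.

In addition, for each $X\in\{\text{Alice},\text{Bob}\}$ who speaks:

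- **(G2)** If $X$ owns $h$ layers of $\mathbb Z_k$, then at least $t$ starting layers are needed to reach any $h$ of $X$'s layers in $\mathbb Z$.
- **(G3)** There is a $c$ with $o(c)\ne X$ and $o(c+i)=o(c-i)$ for all $i$.

These conditions imply $t\le h\le k/2$.

**Fourier weights.** A distribution $\mu$ on $\mathbb F_2^E$ is *$\sigma$-flat* if its density relative to the uniform distribution is at most $2^\sigma$. The *weight* of $S\subseteq E$ is
$$w_\mu(S)=\Big(\mathbb E_{\xi\sim\mu}(-1)^{\sum_{e\in S}\xi_e}\Big)^2 .$$
The following level inequality is standard; see, e.g., [KK19].

**Fact 2.2.** If $\mu$ is $\sigma$-flat, then $\sum_Sw_\mu(S)\le2^\sigma$. Moreover, for every $S_0\subseteq E$ and $1\le j\le\sigma$,
$$\sum_{S\subseteq E\setminus S_0,\ |S|=j}w_\mu(S_0\cup S)\le(4\sigma/j)^j .$$

*Proof.* The first bound follows from Parseval's identity. For the second, let $F$ be the density of $\mu$ multiplied by the character of $S_0$. Then $\|F\|_1=1$ and $\|F\|_\infty\le2^\sigma$. For $0\le\theta\le1$, Bonami's inequality [Bon70] gives
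$$\sum_S\theta^{|S|}\widehat F(S)^2\le\|F\|_{1+\theta}^2\le4^{\theta\sigma}.$$
Take $\theta=j/\sigma$. ∎

**Fact 2.3.** Fix $\eta>0$. For large $m$, every even permutation of $[m]$ is a product of $O_\eta(1)$ even involutions, each moving at most $\eta m$ points.

*Proof.* Every permutation is a product $\tau_1\tau_2$ of two involutions. If both are odd, split off a transposition from each, writing $\tau_1=\tau_1'a$ and $\tau_2=b\tau_2'$. Then write $ab=(ae)(eb)$, where $e$ is a transposition disjoint from $a$ and $b$. This gives at most four even involutions. Divide the transpositions of each into $O_\eta(1)$ small groups of even size. ∎

## 3 A Double Cover Lemma

Fix a game and a value of $s$. We define one quantity for finding cycles and one for detecting that they have changed. Let $E_X$ be the set of edges of player $X$.

**Definition 3.1 (Finding).** Suppose $X=q_T$ is Alice or Bob. A *$T$-selector* consists of:

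- a deterministic $s$-bit protocol with $T-1$ messages;
- a rule assigning a $2s$-flat distribution $\mu$ on $\mathbb F_2^{E_X}$ to each input of $X$ and each transcript.

On a graph of width $m$ whose product is the identity, let
$$W=\sum_{1\le|C|\le m/2}w_\mu(E_X(C)).$$
Here $C$ ranges over sets of cycles, and $E_X(C)$ is the set of $X$'s edges on those cycles. Let $\beta_T(m)$ be the supremum of $\mathbb E_{\mathcal D_{\rm id}}\min\{1,\sqrt W\}$ over all $T'$-selectors with $T'\le T$. It is $0$ if there are none.

For example, if $\mu$ fixes the coordinates in a set of $2s$ edges and is uniform elsewhere, then $W\ge1$ exactly when this set contains all of $X$'s edges on some cycle.

**Definition 3.2 (Detecting).** Let $m$ be even. Choose:

- a deterministic $s$-bit protocol with at most $T$ messages;
- a player $Y\in\{\text{Alice},\text{Bob}\}$ and a permutation $g\in S_m$;
- a partition of $V_0$ into pairs, and an involution $\tau$ that swaps an even number of these pairs and fixes all other points.

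The *extended view* consists of the transcript, all inputs except that of $Y$, and, for every vertex, the pair containing its origin. Let $\alpha_T(m)$ be the maximum, over all these choices, of the total variation distance between the extended views under $\mathcal D_g$ and $\mathcal D_{g\tau}$.

**Lemma 3.3 (Double Cover Lemma).** $\alpha_T(2m)\le4\beta_T(m)+2^{3-s}$.

*Proof.* Sample a graph $\Gamma$ of width $m$ from $\mathcal D_{\rm id}$. Independently, give Alice a uniform vector $\xi$ of even Hamming weight on her edges, and give Bob such a vector $\eta$ on his. Call these bits *signs*, and give all other edges sign $0$.

Form the double cover of $\Gamma$. An edge $u\to v$ with sign $b$ becomes the two edges $(u,a)\to(v,a+b)$ for $a\in\mathbb F_2$. Let $x_v$ and $y_v$ be the sums of $\xi$ and $\eta$ along the cycle of $\Gamma$ through $v\in V_0$. Given $\Gamma$, the vectors $x$ and $y$ are independent and uniform on the even-weight subspace $\mathcal E\subseteq\mathbb F_2^m$. The product of the cover is
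$$(v,a)\mapsto(v,a+x_v+y_v).$$

Identify the given pairs with the sets $\{v\}\times\mathbb F_2$. Then $\tau$ corresponds to a vector $z_\tau\in\mathcal E$. Apply (L1) with public randomness, apply (L2) with $g$, and run the protocol. Conditioned on $x+y=0$, its input has distribution $\mathcal D_g$. Conditioned on $x+y=z_\tau$, its input has distribution $\mathcal D_{g\tau}$.

Fix the public randomness, and let $\Pi$ be the transcript. By symmetry, assume $Y$ is Alice. The extended view is then a function of $(\Gamma,\Pi,\eta)$. Let $P$ be the law of this triple, and let $P_z$ be its law conditioned on $x+y=z$. It suffices to show, for every $z\in\mathcal E$, that
$$\|P_z-P\|_{\rm tvd}\le2\beta_T(m)+2^{2-s}.\tag{1}$$

Condition on $(\Gamma,\Pi)$ in the original experiment, with no constraint on $x+y$. By the rectangle property, $\xi$ and $\eta$ remain independent. Moreover, $\xi$ is uniform on a set $\mathcal A$ determined by Alice's part of $\Gamma$ and by the transcript up to her last message.

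Let $f$ be the conditional density of $x$ relative to the uniform distribution on $\mathcal E$. Let $\epsilon_A$ and $\epsilon_B$ be the total variation distances of the conditional laws of $x$ and $y$ from uniform. Bayes' rule gives $P_z=P\cdot f(z+y)$. The function $y\mapsto(1-f(z+y))_+$ takes values in $[0,1]$ and has mean $\epsilon_A$ for uniform $y$. Hence
$$\|P_z-P\|_{\rm tvd}=\mathbb E\,(1-f(z+y))_+\le\mathbb E[\epsilon_A+\epsilon_B].$$

If Alice has not spoken, then $\epsilon_A=0$. Otherwise, let $\mu$ be uniform on $\mathcal A$. Given $\Gamma$, the probability of a transcript is at most the fraction of even-weight vectors that lie in its set $\mathcal A$. There are at most $2^s$ transcripts, so $\mu$ is $2s$-flat except with probability $2^{1-s}$.

Every nontrivial character of $\mathcal E$ is represented by a set $C$ with $1\le|C|\le m/2$. Cauchy–Schwarz and Parseval therefore give $\epsilon_A\le\min\{1,\sqrt W\}$.

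Now fix the values of $\xi$ and $\eta$, and replace $\mu$ by the uniform distribution whenever it is not $2s$-flat. Then $\mu$ is the output of a selector on $\Gamma$ at the time of Alice's last message. Averaging over $\xi$ and $\eta$ gives $\mathbb E\,\epsilon_A\le\beta_T(m)+2^{1-s}$. The same bound holds for Bob, which proves (1). ∎

## 4 The Lower Bound for Gap Cycle Counting

We prove the following general form of the lower bound in Result 1.

**Theorem 1.** Let $G_0$ and $G_1$ be nonisomorphic 2-regular graphs on $n$ vertices whose cycle lengths are all multiples of $k$. Consider the task of deciding whether the input is isomorphic to $G_0$ or to $G_1$.

1. If $t=\lfloor k/2p\rfloor\ge2$, every $p$-pass algorithm uses $\Omega(n^{1-1/t})$ space.
2. Suppose $k$ is even and the input is split into two perfect matchings, held by Alice and Bob. If $t=\lceil k/2r\rceil\ge2$, every $r$-message protocol uses $\Omega(n^{1-1/t})$ bits.

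Theorem 1 will follow from a statement about games.

**Theorem 2.** Fix a $t$-hard game with $t\ge2$. Let $s\ge t\log m$ and $\delta=m(s/m)^t$. For every $s$-bit protocol and all $g,g'\in S_m$ of the same sign, the referee's views under $\mathcal D_g$ and $\mathcal D_{g'}$ are at total variation distance $O(\sqrt\delta)$.

The sign condition is necessary here, because the players can announce the signs of their permutations. It disappears from Theorem 1 because the layers are not given there.

In proving Theorem 2, we may assume that the protocol is deterministic and that $\delta$ is below any fixed constant. Then $m$ is large, $s/m\le m^{-1/t}$ is small, and $2^{-s}\le\delta$.

### 4.1 Two Hard Games

**The streaming game.** Let $k=2pt$. There are $p+1$ players, and
$$o(i)=p+1-\operatorname{dist}(i,2p\mathbb Z).$$
The speaking order is $p-1$ repetitions of $1,2,\dots,p+1$, followed by one more turn of player 1. Alice is player 1 and Bob is player 2. Bob speaks only if $p\ge2$.

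Condition (G1) is immediate, and (G3) holds with $c=0$. For (G2), call the multiples of $2p$ *peaks*. Each step of a walk at which the owner's number decreases forces a new pass. If a starting layer reaches two layers on opposite sides of a peak, then one of the two walks descends from that peak.

- Descending to Alice takes $p$ decreases, so it would end in pass $p+1$ or later. Thus a starting layer reaches at most one of her layers, and she has $h=t$.
- Descending to Bob takes $p-1$ decreases, so it would end in pass $p$ or later, when he no longer speaks. Thus a starting layer reaches at most two of his layers, and he has $h=2t$ when $p\ge2$.

The game is therefore $t$-hard.

**The two-party game.** Alice and Bob own alternate layers and send $r$ alternating messages, the last one from Alice. Conditions (G1) and (G3) are immediate. A layer reaches only layers within distance $r-1$, and hence at most $r$ layers of either player. Since $h=k/2$, the game is $\lceil k/2r\rceil$-hard.

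### 4.2 The High Level Plan

The following lemma complements Lemma 3.3 and makes the induction possible.

**Lemma 4.1.** In the setting of Theorem 2, if $2k$ divides $m$ and $T\ge1$, then
$$\beta_T(m)\le2\alpha_{T-1}(m)+O(\sqrt\delta).$$

We prove it in three steps. We first discard the terms of $W$ that involve many cycles. We then replace the $k$-cycles by $k^2$-cycles, at a cost of $2\alpha_{T-1}(m)$. Finally, we fold the long cycles onto paths with independent layers.

Since $\alpha_T$ is nondecreasing in $T$, it suffices to consider a $T$-selector. Fix one, with speaker $X$ and output $\mu$, and let $h$ and $c$ be as in Definition 2.1.

### 4.3 Step One: Discarding Large Sets of Cycles

Write $W=W_{\rm lo}+W_{\rm hi}$, where $W_{\rm hi}$ contains the terms with $|C|>s$.

To sample $\mathcal D_{\rm id}$, take independent uniform bijections $\gamma_i:[m]\to V_i$ and set $\pi_i=\gamma_{i+1}\gamma_i^{-1}$. No two layers of $X$ are adjacent. So, given $X$'s input, the bijections $\gamma_i$ for $X$'s layers $i$ are still independent and uniform.

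Consider a fixed set with $d$ edges in each of $X$'s layers, where $s<d\le m/2$. Given $X$'s input, it has the form $E_X(C)$ with probability
$$\binom md^{1-h}\le\binom ms^{-1}\le(s/m)^s.$$
For each input of $X$, there are at most $2^s$ possible distributions $\mu$, one per transcript. Each has total weight at most $2^{2s}$. Summing over all of them gives
$$\mathbb E\,W_{\rm hi}\le(8s/m)^s\le2^{-s}.\tag{2}$$

### 4.4 Step Two: Lengthening the Cycles

Let $M=m/k$, which is even. Let $g\in S_m$ consist of $M$ cycles of length $k$, which we call *blocks*. An edge belongs to the block containing its origin.

Call a nonempty set $S\subseteq E_X$ *balanced* if it meets at most $s$ blocks and, within each block, has equally many edges in each of $X$'s layers. Define
$$W_g=\sum_{S\text{ balanced}}w_\mu(S).$$
When the product is the identity, every set counted in $W_{\rm lo}$ is balanced. Thus $W_{\rm lo}\le W_g$.

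Write $g=\tau_1\tau_2$, where each $\tau_i$ acts on every block as a reflection of the same type. Each $\tau_i$ is an even involution because $M$ is even. Its transpositions extend to a pairing within the blocks because $k$ is even.

Apply Definition 3.2 to the pairs $(\mathcal D_{\rm id},\mathcal D_{\tau_1})$ and $(\mathcal D_{\tau_1},\mathcal D_g)$, taking $Y\ne X$. In both cases the extended view determines $X$'s input, the transcript, and the block of every edge. It therefore determines $W_g$, and
$$\mathbb E_{\mathcal D_{\rm id}}\min\{1,\sqrt{W_{\rm lo}}\}\le\mathbb E_{\mathcal D_g}\min\{1,\sqrt{W_g}\}+2\alpha_{T-1}(m).\tag{3}$$

We average (3) over all $g$ of this cycle type. On the right, the input becomes a uniform layered graph whose cycles all have length $k^2$. The blocks are exactly these cycles, so $W_g$ depends only on the graph. Call it $W^*$.

### 4.5 Step Three: Folding the Long Cycles

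Let $H=k^2/2$. A *path system* has vertex sets $U_1,\dots,U_H$ of size $M$ and independent uniform bijections $\rho_i:U_i\to U_{i+1}$ for $1\le i<H$. Player $o(c+i)$ owns $\rho_i$. Selectors are defined on path systems as before.

A nonempty set of $X$'s edges is *spread* if it meets at most $s$ of the $M$ paths and has at least $h$ edges on each path that it meets. We prove the next proposition in Section 6.

**Proposition 4.2.** For every $T$-selector on a path system, with output $\nu$,
$$\mathbb E\sum_{S\text{ spread}}6^{|S|}w_\nu(S)=O(\delta).$$

**Claim 4.3.** $\mathbb E\,W^*=O(\delta)$.

*Proof.* Given a path system, form the cyclic sequence of $2H$ matchings
$$\mathrm{id},\ \rho_1,\dots,\rho_{H-1},\ \mathrm{id},\ \rho_{H-1}^{-1},\dots,\rho_1^{-1}$$
on fresh copies of the vertex sets, and number them from $0$. They form $M$ cycles of length $k^2$. Put matching $i$ into layer $c+i\bmod k$, and relabel every $V_j$ uniformly at random with public randomness.

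By (G3), each player can compute his part of this graph. Neither identity matching belongs to $X$, since $k$ divides $H$. So there is a two-to-one *folding map* $\varphi$ from $E_X$ to $X$'s edges in the path system.

Mark the edges of matching $0$. Relabelings act transitively on layered graphs with cycles of length $k^2$ and one marked edge of layer $c$ on each cycle. Hence the graph has the distribution from Step Two. Moreover, given the graph, the marks are independent, and each is uniform among $k$ choices. The selector does not see the marks.

Fix the graph and a balanced set $S$ meeting $d$ cycles. We claim that $\varphi(S)$ is spread with probability at least $2^{-d}$.

A cycle containing at least $2h$ edges of $S$ always gives at least $h$ images. Any other cycle met by $S$ contains exactly $h$ of its edges, one in each layer of $X$. Measure their positions from the mark. Two of them have the same image exactly when their positions sum to $0$ modulo $k^2$.

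These positions are distinct modulo $k$, so at most $h/2$ pairs sum to $0$ modulo $k$. Moving the mark by $jk$ changes such a sum by $-2jk$. Each pair therefore collides for at most two of the $k$ marks, and some pair collides with probability at most $h/k\le1/2$. Independence across cycles proves the claim. Since $d\le|\varphi(S)|$, we obtain
$$\mathbb E\,W^*\le\mathbb E\sum_{S:\ \varphi(S)\text{ spread}}2^{|\varphi(S)|}w_\mu(S).\tag{4}$$

For each edge $e$ of $X$ in the path system, independently choose one of the three nonempty subsets $J_e\subseteq\varphi^{-1}(e)$ at random. Let $\nu$ be the image of $\mu$ under the map
$$\xi\mapsto\Big(\sum_{e'\in J_e}\xi_{e'}\Big)_e .$$
This map is linear and surjective, so $\nu$ is $2s$-flat. Also $w_\nu(S')=w_\mu(\bigcup_{e\in S'}J_e)$, and therefore
$$\sum_{S:\ \varphi(S)=S'}w_\mu(S)=3^{|S'|}\,\mathbb E_J\,w_\nu(S').$$
Once the relabeling and the choices $J_e$ are fixed, $\nu$ is the output of a $T$-selector on the path system. Proposition 4.2 now bounds (4) by $O(\delta)$. ∎

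Lemma 4.1 follows from (2), (3), Claim 4.3, and Jensen's inequality.

### 4.6 Putting Everything Together

*Proof of Theorem 2.* First suppose that $K=2^{R+1}k$ divides $m$. Lemmas 3.3 and 4.1 give
$$\alpha_T(m)\le8\alpha_{T-1}(m/2)+O(\sqrt\delta).$$
Apply this $R$ times, noting that each halving changes $\delta$ by a constant factor. Lemma 3.3 gives $\alpha_0\le2^{3-s}$, so $\alpha_R(m)=O(\sqrt\delta)$.

For general $m$, let $m_0\ge m/2$ be the largest multiple of $K$ that is at most $m$. By Fact 2.3 and the triangle inequality, it suffices to compare $\mathcal D_g$ with $\mathcal D_{g\tau}$, where $\tau$ is an even involution moving at most $m_0$ points.

Take a graph of width $m_0$ whose product is the identity or $\tau$. Add $m-m_0$ public $k$-cycles, and apply (L1) and (L2). The result has distribution $\mathcal D_g$ or $\mathcal D_{g\tau}$. The referee's views are thus at distance at most $\alpha_R(m_0)=O(\sqrt\delta)$. ∎

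*Proof of Theorem 1.* We first remove the sign condition in an arbitrary $t$-hard game. Give layer $i$ the color $\chi(i)=\operatorname{dist}(i,k\mathbb Z)$. By (G1), the color determines the owner.

For a partition $\lambda$ of $m$, let $\mathcal G_\lambda$ be the undirected graph with cycles of lengths $k\lambda_j$, each colored periodically by $\chi$, and with uniformly random vertex names. By Theorem 2, the referee's views under $\mathcal G_\lambda$ and $\mathcal G_{\lambda'}$ are $O(\sqrt\delta)$-close if the numbers of parts have the same parity. It remains to connect the two parities, which we do for $(m)$ and $(m-2,2)$.

Take a cycle $e_0,\dots,e_{mk-1}$ in which $e_i$ has color $\chi(i)$. Consider the vertex-disjoint paths
$$Q_0=(e_k,e_{k-1},\dots,e_1),\qquad Q_j=(e_{2jk},\dots,e_{2jk+k-1})\quad(1\le j<\lfloor m/2\rfloor).$$
Each is colored $\chi(0),\dots,\chi(k-1)$. Replace these paths by a layered graph of width $\lfloor m/2\rfloor$, cut open at $V_0$. Keep all other edges public, and rename the vertices at random.

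If the product is the identity, we obtain $\mathcal G_{(m)}$. Now suppose it is the even permutation $(0\,1)(2\,3)$. Exchanging the ends of $Q_2$ and $Q_3$ splits off a $2k$-cycle. Exchanging the ends of $Q_0$ and $Q_1$ only reverses the arc between them, because these two paths point in opposite directions. The coloring stays periodic because $\chi(-i)=\chi(i)$. So we obtain $\mathcal G_{(m-2,2)}$.

By Theorem 2, all the distributions $\mathcal G_\lambda$ therefore give $O(\sqrt\delta)$-close views. For a small constant $a>0$ and $s=\lfloor a\,m^{1-1/t}\rfloor$, this distance is below $1/3$. Applying this to the two-party game proves part 2.

For part 1, use the streaming game with $k'=2pt\le k$ layers and $m=n/k$. The owner of color $0$ subdivides each of its $m$ edges into $k-k'+1$ edges, using fresh vertices. This turns every $jk'$-cycle into a $jk$-cycle.

Order the stream by player, from $1$ to $p+1$. The players simulate a $p$-pass algorithm by writing its memory after each turn, and the referee finishes the last pass. The communication is at most $R$ times the space, so the space is $\Omega(n^{1-1/t})$. ∎

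The noisy problem of [AN21] consists of $2u$ cycles of length $k$, or $u$ cycles of length $2k$, together with $4u$ paths with $k-1$ edges. Adding fixed paths to a noiseless instance proves its lower bound. Appendix A gives the upper bounds and completes the proof of Result 1.

## 5 Other Graph Streaming Lower Bounds via Reductions

We use the reductions standard in this line of work [AKSY20, AN21]. A graph is *$\varepsilon$-far* from a property if at least $\varepsilon n$ edges must be changed to obtain it. A $(1+\varepsilon)$-approximation is a value between $\mathrm{OPT}/(1+\varepsilon)$ and $\mathrm{OPT}$.

*Proof of Result 2.* Let $k<1/\varepsilon$, and let $n$ be a large multiple of $2k$. Each problem solves one of the tasks in Theorem 1.

- **Connectivity.** A Hamiltonian cycle is connected. A union of $k$-cycles needs $n/k-1\ge\varepsilon n$ more edges.
- **Cycle-freeness.** Drop the first edge of the stream. A Hamiltonian cycle becomes a path, while a union of $k$-cycles retains $n/k-1$ cycles.
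- **Minimum spanning tree.** Give the edges weight 1, and join a new vertex to all others by edges of weight 2. The optimum is $n+1$ for a Hamiltonian cycle and $n+n/k$ for $k$-cycles.
- **Bipartiteness.** For odd $k$, a union of $k$-cycles needs $n/k$ deletions. A union of $2k$-cycles is bipartite.
- **Matching size and maximum cut.** For odd $k$, both values are larger by a factor $k/(k-1)>1+\varepsilon$ on $2k$-cycles than on $k$-cycles.

All these graphs are planar. The first three reductions also work for even $k$. ∎

**Optimality.** Suppose $1/\varepsilon$ is not an integer. A 2-regular graph that is $\varepsilon$-far from connected has at least $\varepsilon n$ cycles. At most $n/\lceil1/\varepsilon\rceil$ of them are longer than $1/\varepsilon$, so $\Omega(n)$ are shorter. Proposition A.1 finds one of these. The same argument with odd cycles applies to bipartiteness. Thus, with the largest admissible $k$, both testing bounds are tight on 2-regular graphs up to a factor $O(\log n)$.

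## 6 A Lower Bound for Chasing Many Pointers

We prove Proposition 4.2. Put $\kappa=4Hs$ and $\Lambda=R\kappa$. Since $s/m$ is small, we have $4\Lambda\le M$.

### 6.1 Revealing Edges

We refine the protocol so that each player reveals a few edges and the rest remain unpredictable.

For one player, let $\Omega$ be his set of inputs, and let $\Omega_\zeta$ be the inputs containing a set $\zeta$ of edges. For $A\subseteq\Omega$ and $\Omega_\zeta\ne\emptyset$, define
$$\psi(A,\zeta)=2^{-|\zeta|}\,\frac{|A\cap\Omega_\zeta|}{|\Omega_\zeta|}.$$
The player has a public state $(A,\zeta)$, initially $(\Omega,\emptyset)$. We maintain
$$A\subseteq\Omega_\zeta,\qquad\psi(A,\zeta')\le\psi(A,\zeta)\quad\text{for all }\zeta'\supseteq\zeta.\tag{5}$$

On his turn, partition $A$ according to his next message. For each class $A'$, repeat the following while $|A'|\ge2^{-\kappa}|A|$:

1. Choose $\zeta'\supseteq\zeta$ maximizing $\psi(A',\zeta')$.
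2. Make $(A'\cap\Omega_{\zeta'},\zeta')$ a possible new state, and remove those inputs from $A'$.

The player announces the new state containing his input. The edges of $\zeta'\setminus\zeta$ are *revealed* at this time. If his input is left over, the process *fails*. The announcements so far form the *history*. Given a history without failure, the inputs are independent and uniform on their current sets.

By maximality, each new state satisfies (5). Its value of $\psi$ is at least $\psi(A',\zeta)\ge2^{-\kappa}\psi(A,\zeta)$. Since $\psi(A,\zeta)\le2^{-|\zeta|}$, a player who has spoken $j$ times has revealed at most $j\kappa$ edges. So at most $\Lambda$ edges are revealed in total. The probability of failure is at most $R\,2^{s-\kappa}$.

Let $Z$ be a set of at most $\Lambda$ possible edges, none of them revealed. Applying (5) to each player gives
$$\Pr[\text{all of }Z\text{ is present}\mid\text{history}]\le\Big(\frac2{M-2\Lambda}\Big)^{|Z|}\le(4/M)^{|Z|}.\tag{6}$$
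If $Z$ avoids $X$'s layers, this also holds when we further condition on $X$'s input.

### 6.2 Counting Revealed Paths

A *template* is a list of intervals of layers. Every position in it is labeled with a time at which the owner of its layer speaks. By (G1), adjacent labels differ. A *seed* is a position whose label is smaller than those of all its neighbors in the interval.

A *copy* of a template is a list of edge-disjoint paths, one spanning each interval, whose edges are revealed at the labeled times. Let $N(F)$ be the number of copies of the template $F$. Set it to $0$ if the process fails by the largest time in $F$.

**Lemma 6.1.** Suppose $F$ has at most $\Lambda$ positions and all its labels are below $T$. If it has $a$ seeds and $b$ intervals, then
$$\mathbb E\,N(F)\le\Lambda^a(4/M)^{a-b}.$$

*Proof.* We induct on the largest label $\ell$. The empty template has one copy. Delete the positions labeled $\ell$ to obtain $F'$. The deleted positions are pairwise nonadjacent, and each is of one of three kinds:

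- an entire interval, which we call *isolated*;
- an end of a longer interval;
- an interior position.

Suppose $j$ are isolated and $j'$ are interior. Then $F'$ has $a-j$ seeds and $b-j+j'$ intervals.

Condition on the history before time $\ell$, which determines the copies of $F'$. Fix one copy. If it extends to a copy of $F$, the interior positions must be filled by $j'$ specified, distinct, unrevealed edges. By (6), these are all present with probability at most $(4/M)^{j'}$. Given the graph, the end positions can be filled in at most one way, and the isolated positions in at most $\Lambda^j$ ways. Hence
$$\mathbb E\,N(F)\le\Lambda^j(4/M)^{j'}\,\mathbb E\,N(F'),$$
and the induction hypothesis gives the bound. ∎

### 6.3 Proof of Proposition 4.2

A spread set has at most $Hs$ edges. By Fact 2.2, and since $H\ge8$, executions that fail contribute at most
$$R\,2^{s-\kappa}\cdot6^{Hs}\,2^{2s}\le R\,2^{-s}=O(\delta).$$
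From now on we count only executions without failure.

Fix $1\le d\le s$, and consider spread sets $S$ that meet exactly $d$ paths, listed in some order. The *type* of a path records, for each edge, whether and when it was revealed, and whether it lies in $S$. There are at most $(2R)^{Hd}$ lists of types. Fix one.

Label each revealed position by its time. Give the label $T$ to each unrevealed position of $X$ that lies in $S$ or is adjacent to a revealed position. The maximal labeled intervals form a template $F$, say with $a$ seeds and $b$ intervals. In a copy of $F$, we interpret the label $T$ as "an edge of $X$ not revealed before time $T$." Such a copy determines $S$.

**There are many seeds.** Every labeled position is joined to a seed by a walk along which the labels increase from the seed. So the layer of that seed reaches the layer of the position. Each path has at least $h$ edges of $S$, so (G2) gives $a\ge td$.

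**The gaps are unlikely to close.** There are $b-d$ gaps between consecutive intervals on the same path. The first position of each gap does not belong to $X$. Indeed, its labeled neighbor either belongs to $X$, in which case (G1) applies, or is revealed, in which case a position of $X$ would have been labeled $T$.

Condition on the history and on $X$'s input. This fixes $\nu$ and the copies of $F$. For a given copy, a gap containing $j\ge1$ positions of other players has at most $M^{j-1}$ possible routes between its endpoints. By (6), the probability that all gaps are filled by distinct unrevealed edges is at most
$$4^{Hd}M^{-(b-d)}.\tag{7}$$

**The copies have small total weight.** We bound the expected sum of $w_\nu(S)$ over copies of $F$ by repeating the induction step of Lemma 6.1 with $\ell=T$. Only the treatment of the $j$ isolated positions changes.

All of these positions lie in $S$. Fix $X$'s input and the rest of the copy, which determines the remaining part $S_0$ of $S$. Apply Fact 2.2 with $\sigma=Hs\ge j$. The total weight of all ways to fill the isolated positions is at most
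$$j!\,(4Hs/j)^j\le\Lambda^j.$$
For $j=0$, we use $w_\nu\le1$ instead. This is the same factor as in Lemma 6.1, so the expected sum is at most $\Lambda^a(4/M)^{a-b}$.

Multiplying by (7), the expected weight for this list of types is at most
$$4^{Hd}M^d(4\Lambda/M)^a\le\big(4^HM(4\Lambda/M)^t\big)^d.$$
Finally, we sum over types and over $d$, using $|S|\le Hd$. The executions without failure contribute at most
$$\sum_{d\ge1}\Big((48R)^HM(4\Lambda/M)^t\Big)^d=O(\delta),$$
because $M(4\Lambda/M)^t=O(\delta)$ and $\delta$ is sufficiently small. ∎

## Appendix A: Optimal Algorithms for Gap Cycle Counting

**Proposition A.1.** Let $t=\max\{1,\lfloor k/2p\rfloor\}$. Consider a graph of maximum degree two and any family of $\Omega(n)$ of its cycles, each of length at most $k$. In $p$ passes and $O(n^{1-1/t}\log n)$ space, one can store an entire cycle of the family with probability at least $9/10$.

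*Proof.* In the first pass, sample each edge independently with probability $q=Cn^{-1/t}$, for a large constant $C$, and store it with depth $0$. In every pass, when an edge arrives next to a stored edge of depth $j<k$, store it with depth $j+1$, keeping the smallest depth found. Abort if more than $100qn$ edges are sampled. Each sample accounts for $O(k)$ stored edges, which gives the space bound.

A sampled edge *covers* another edge if it can walk there with at most $p-1$ steps that go to an edge earlier in the stream. Covered edges are stored. We show that every cycle of length $\ell\le k$ can be covered by $t$ of its edges.

First, any $2p$ consecutive edges are covered by the earlier of the two middle ones.

Second, some edge covers $4p-1$ consecutive edges, or the whole cycle. Suppose the arrival times have $a$ ascents and $b$ descents going clockwise, so $a+b=\ell$. Define a periodic height that rises by $1/a$ at an ascent and falls by $1/b$ at a descent. Start at an edge of minimum height.

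Going clockwise, at least $pa/b$ ascents precede the $p$-th descent. So at least $p\ell/b-1$ steps are possible. Symmetrically, at least $p\ell/a-1$ steps are possible counterclockwise. Counting along the unrolled cycle, the number of covered edges is at least
$$p\ell(1/a+1/b)-1\ge4p-1.$$

Thus one edge suffices if $\ell<4p$. Otherwise
$$1+\lceil(\ell-4p+1)/2p\rceil=\lfloor\ell/2p\rfloor$$
edges suffice. Each cycle of the family has its covering edges sampled with probability at least $q^t=C^t/n$, independently of the others. Taking $C$ large proves the proposition. ∎

For two parties, let $t=\lceil k/2r\rceil$. The first speaker samples each of his edges with probability $Cn^{-1/t}$ and sends the sample, aborting if it is too large. Each later message lists the speaker's edges adjacent to those in the previous message.

After $r$ messages, each sample has grown into a path containing $r$ consecutive edges of the last speaker. So $t$ suitably placed samples give the receiver an entire $k$-cycle. The same calculation shows that $O(n^{1-1/t}\log n)$ bits suffice.

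## Appendix B: Removing the Noise When $k$ Grows

In this appendix all constants are absolute. We use the following bound, established in the proof of [AN21, Theorem 2].

> Let $u$ be even. A stream presents $d$ perfect matchings between consecutive vertex sets of size $3u$. Let $\pi$ be their composition. Fix a set $S$ of $u$ starting vertices and a set $B$ containing half of the final vertices. Distinguishing $\pi(S)\subseteq B$ from $\pi(S)\cap B=\emptyset$ in $p$ passes requires $\Omega(p^{-5}u^{1-O(p/d)})$ space.

**Theorem 3.** For all $k,p,m$ and every even permutation $g\ne\mathrm{id}$ of $[m]$, distinguishing layered graphs with product $\mathrm{id}$ from those with product $g$ in $p$ passes requires $\Omega(p^{-5}m^{1-O(p/k)})$ space.

With $n=km$, this covers $k$-cycles versus $2k$-cycles when $4\mid m$, and versus a Hamiltonian cycle when $m$ is odd.

*Proof.* We cancel the noise with a commutator, an idea that goes back to Barrington [Bar89] and was used to change cycle types by Miles [Mil14]. We may assume that $k$ and $m$ exceed a large constant.

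Let $u$ be the largest even integer with $12u\le m$. Identify $12u$ of the points with $[3u]\times\mathbb F_2^2$, and let $\pi$ act on the first coordinate. For $S'\subseteq S$, define two involutions that fix all points not listed:
$$a(v,i,j)=(v,i+1,j)\quad(v\in B),\qquad b(v,i,j)=(v,i,j+i)\quad(v\in S').$$
Put $y=\pi^{-1}a\pi$.

If $\pi(S)\cap B=\emptyset$, then $y$ and $b$ have disjoint supports, so $(yb)^2=\mathrm{id}$. If $\pi(S)\subseteq B$, then $(yb)^2$ sends $(v,i,j)$ to $(v,i,j+1)$ for $v\in S'$ and fixes everything else.

By choosing $S'$ and conjugating, we can make the second outcome any even involution moving at most $4u$ points. By Fact 2.3, a product of $O(1)$ such words equals $\mathrm{id}$ in the first case and $g$ in the second.

This product uses $O(d)$ layers. Choose $d=\Theta(k)$ so that it fits, and pad with identity layers. Each input edge produces $O(1)$ edges of the new graph, and all other edges are fixed. The reduction can therefore be run in the stream. ∎
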